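# The Humphreys–Verma conjecture is false

Claude

*Autonomous unpublished manuscript*

**Abstract.** Humphreys and Verma conjectured that every projective indecomposable module for a Frobenius kernel of a simple, simply connected algebraic group extends to the group. We give counterexamples in characteristic 3, in type $F_4$ and in type $C_n$ for every $n\ge5$. An extension would give a multiplicative splitting of Frobenius between corners of the hyperalgebra, like the one Yoshii constructed for $\mathrm{SL}_2$. We show that such a splitting forces an inequality between decomposition numbers, and we exhibit Weyl modules that violate it. All calculations can be checked by hand.

## 1. Introduction

Let $G$ be a simple, simply connected algebraic group over an algebraically closed field $k$ of characteristic $p>0$, with Frobenius kernels $G_r$. For a $p^r$-restricted weight $\lambda$, let $Q_r(\lambda)$ be the projective cover, and also the injective hull, of the simple $G_r$-module $L(\lambda)$. We say that $Q_r(\lambda)$ *lifts* if it is the restriction of a rational $G$-module. The Humphreys–Verma conjecture, which goes back to 1973 [HV], asserts that every $Q_r(\lambda)$ lifts.

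**Previous results.** Let $h$ be the Coxeter number.

- Ballard [B] proved the conjecture for $p\ge 3h-3$, and Jantzen [J1] for $p\ge 2h-2$. The best general bound is $p\ge 2h-4$, due to Bendel, Nakano, Pillen and Sobaje [BNPS3].
- The same four authors disproved Donkin's stronger conjecture that the lift can be chosen to be a tilting module [BNPS1, BNPS2]. Their examples do not exclude other lifts.
- Donkin and Geranios [DG] constructed a non-tilting lift in the first of those examples, $G_2$ with $p=2$. This completed the proof of the Humphreys–Verma conjecture in rank two.

In September 2026 the conjecture was described as "still open for all $p$" [BNPS4, §4.1]. We disprove it. Fundamental weights are numbered as in Bourbaki.

**Theorem A.** *Let $p=3$.*

1. *If $G$ has type $F_4$, then $Q_1(\omega_1+\omega_4)$ does not lift.*
2. *If $G=\mathrm{Sp}_{2n}$ with $n\ge5$, then $Q_1(\omega_{n-4})$ does not lift.*
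3. *For each of these groups and every $r\ge1$, some $Q_r(\nu)$ does not lift.*

The prime 3 is good for type $C$, so the failure is not confined to bad primes or exceptional groups.

The proof rests on a numerical obstruction that is valid for all $G$ and $p$. Write $\Delta(\nu)$ for the Weyl module, $\nabla(\nu)$ for the dual Weyl module, and $J(\nu)=\sum_{i>0}\operatorname{ch}\Delta(\nu)^i$ for the sum over the Jantzen filtration.

**Theorem B.** *Let $\lambda$ be $p$-restricted, and let $\sigma,\tau,\mu$ be dominant with $\sigma\neq\tau$. Put $f=\lambda+p\sigma$ and $a=\lambda+p\tau$. Assume:*

- **(i)** $[\Delta(\sigma):L(\tau)]\neq0$;
- **(ii)** $[J(f):L(a)]=1$;
- **(iii)** *$\Delta(\mu)$ has no composition factor $L(\lambda+p\sigma')$ with $\sigma'>\sigma$.*

*If $Q_1(\lambda)$ lifts, then $[\Delta(\mu):L(a)]\ge[\Delta(\mu):L(f)]$.*

**Origin of the method.** For $\mathrm{SL}_2$, Yoshii [Y, Proposition 5.4] modifies the Frobenius splitting of Gros and Kaneda [GK]. He obtains an algebra homomorphism $Z:\mathcal U\to E\,\mathcal U E$, where $\mathcal U$ is the hyperalgebra and $E$ is a primitive idempotent of the hyperalgebra of $G_1$. He uses $Z$ to transport idempotents. We obtain an analogous map from a hypothetical lift and use it to transport a relation $vu=0$.

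The functor $\operatorname{Hom}_{G_1}(Q,-)$ used below also appears in [KN, BNPS2]. The 14-dimensional Weyl module $\Delta(\omega_2)$ of $\mathrm{Sp}_6$, which underlies our examples, also underlies the characteristic 3 examples of [BNPS2].

Sections 2–4 prove Theorem B and the $F_4$ case. Sections 5 and 6 prove the rest of Theorem A.

## 2. Standard facts

Let $\mathcal O$ be the ring of Witt vectors of $k$. It is a complete discrete valuation ring with uniformizer $p$; let $K$ be its fraction field. Let $\mathcal U_{\mathcal O}$ be the Kostant form over $\mathcal O$, and put $\mathcal U=\mathcal U_{\mathcal O}/p\,\mathcal U_{\mathcal O}$. Finite-dimensional $\mathcal U$-modules are the same as finite-dimensional rational $G$-modules [J2, II.1.20].

The simple module $V_K(\nu)$ in characteristic zero contains minimal and maximal $\mathcal U_{\mathcal O}$-lattices $\Delta_{\mathcal O}(\nu)\subseteq\nabla_{\mathcal O}(\nu)$ with the same highest weight space. They reduce to $\Delta(\nu)$ and $\nabla(\nu)$. The induced map $\Delta(\nu)\to\nabla(\nu)$ has image $L(\nu)$, and the composition factors of $\nabla_{\mathcal O}(\nu)/\Delta_{\mathcal O}(\nu)$ add up to $J(\nu)$.

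We use subscripts for $\rho$-shifted weights: $\Delta_z=\Delta(z-\rho)$, and similarly $L_z$, $J_z$ and the Weyl character $\chi_z$. Thus $\chi_{wz}=\operatorname{sgn}(w)\chi_z$ for $w$ in the Weyl group, and $\chi_z=0$ if $z$ is orthogonal to a root.

**(F1) The Jantzen sum formula** [J2, II.8.19]. With $v_p$ the $p$-adic valuation,
$$J_z=\sum_{\beta>0}\ \sum_{\substack{0<m<\langle z,\beta^\vee\rangle\\ p\mid m}}v_p(m)\,\chi_{z-(\langle z,\beta^\vee\rangle-m)\beta}.$$
For $z'\ne z$ we have $[\Delta_z:L_{z'}]\le[J_z:L_{z'}]$, and one side is zero exactly when the other is.

**(F2) Levi reduction** [J2, II.2.11, II.5.21]. Let $H$ be a standard Levi subgroup. Take the sum of the weight spaces with weights in $\nu+\mathbb Z\Phi_H$. This sends $L(\nu)$, $\Delta_{\mathcal O}(\nu)$ and $\nabla_{\mathcal O}(\nu)$ to the corresponding modules for $H$. Hence $[\Delta(\nu):L(\nu')]$ and $[J(\nu):L(\nu')]$ can be computed in $H$ whenever $\nu-\nu'\in\mathbb Z\Phi_H$.

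**(F3) Idempotents.** Let $S$ be the image of $\mathcal U_{\mathcal O}$ in the endomorphism ring of a lattice. Idempotents lift from $S/pS$ to $S$. For each simple $S$-module $L$ there is a primitive idempotent $e$ with $eL\neq0$; we say that $e$ *belongs to* $L$. The ring $eSe$ is local. If $M$ has finite length, then $eM$ has $\mathcal O$-length $[M:L]$. If $X$ is an $S$-lattice, then $eX$ has rank $[X/pX:L]$.

## 3. Proof of Theorem B

Let $Q$ be a lift of $Q_1(\lambda)$. Identify $G/G_1$ with $G$ by Frobenius. Then
$$C(M)=\operatorname{Hom}_{G_1}(Q,M)^{(-1)}$$
is an exact functor on finite-dimensional $G$-modules. Since $G$ has no nontrivial characters, for every restricted $\lambda'$ and every $G$-module $N$ we have
$$C\big(L(\lambda')\otimes N^{(1)}\big)\cong\begin{cases}N&\lambda'=\lambda,\\0&\lambda'\ne\lambda.\end{cases}\tag{1}$$
By Steinberg's tensor product theorem, $C$ sends $L(\lambda+p\nu)$ to $L(\nu)$ and kills all other simple modules.

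Let $S$ be the image of $\mathcal U_{\mathcal O}$ in $\operatorname{End}_{\mathcal O}(\Delta_{\mathcal O}(\mu)\oplus\Delta_{\mathcal O}(f))$, and put $A=S/pS$. By (F3), the simple $A$-modules are the composition factors of $\Delta(\mu)\oplus\Delta(f)$. Note that $\nabla_{\mathcal O}(f)$ is also an $S$-lattice.

Let $B$ be the image of $\mathcal U$ in $\operatorname{End}_k(C(A))$. By exactness, $C$ sends finite-dimensional $A$-modules to $B$-modules. Now $L(\lambda)\otimes\Delta(\sigma)^{(1)}$ is generated by its highest weight vector, so it is a quotient of $\Delta(f)$. Dually, $L(\lambda)\otimes\nabla(\sigma)^{(1)}$ embeds in $\nabla(f)$. By (1) we obtain maps of $B$-modules
$$C(\Delta(f))\twoheadrightarrow\Delta(\sigma),\qquad\nabla(\sigma)\hookrightarrow C(\nabla(f)).\tag{2}$$

**Step 1: a relation in $B$.** By (iii) and (1), no $B$-module has a weight greater than $\sigma$. Let $\epsilon_\sigma\in B$ be the projection onto the $\sigma$-weight space. The triangular decomposition of $\mathcal U$ gives $\epsilon_\sigma B\epsilon_\sigma=k\epsilon_\sigma$. So $\epsilon_\sigma$ is a primitive idempotent belonging to $L(\sigma)$.

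By (i) and (2), there is a primitive idempotent $\epsilon_\tau\in B$ belonging to $L(\tau)$, and it is nonzero on both $\Delta(\sigma)$ and $\nabla(\sigma)$. The $\sigma$-weight space generates $\Delta(\sigma)$, and it lies in every nonzero submodule of $\nabla(\sigma)$. Hence there are elements
$$u\in\epsilon_\tau B\epsilon_\sigma\ \text{ with }\ u\Delta(\sigma)\ne0,\qquad v\in\epsilon_\sigma B\epsilon_\tau\ \text{ with }\ v\nabla(\sigma)\neq0.$$
The product $vu$ lies in $k\epsilon_\sigma$. It kills $L(\sigma)$, because $\epsilon_\tau L(\sigma)=0$. Therefore $vu=0$.

**Step 2: the splitting.** Choose primitive idempotents $e_\sigma,e_\tau\in S$ belonging to $L(f)$ and $L(a)$ respectively.

For $i\in\{\sigma,\tau\}$, the functor $M\mapsto\epsilon_iC(M)$ on finite-dimensional $A$-modules is exact and $k$-linear. It is therefore given by tensoring with a projective right $A$-module. Its value is one-dimensional on $L(\lambda+pi)$ and zero on the other simple modules, so that projective module is $e_iA$. Fix natural isomorphisms
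$$\epsilon_iC(M)\cong e_iM.$$

An element $b\in\epsilon_jB\epsilon_i$ now defines a natural map $e_iM\to e_jM$. By Yoneda's lemma, this map is multiplication by a unique element $Z(b)\in e_jAe_i$. The assignment $Z$ is linear and multiplicative, so
$$Z(v)Z(u)=0.$$
By (2), $Z(u)$ is nonzero on $\Delta(f)$ and $Z(v)$ is nonzero on $\nabla(f)$.

**Step 3: division by $p$.** Lift $Z(u)$ and $Z(v)$ to elements $\tilde u\in e_\tau Se_\sigma$ and $\tilde v\in e_\sigma Se_\tau$. Then
$$\tilde v\tilde u=pw\qquad\text{for some }w\in e_\sigma Se_\sigma.$$
Put $D=\Delta_{\mathcal O}(f)$ and $D'=\nabla_{\mathcal O}(f)$. The lattice $e_\sigma D=e_\sigma D'$ has rank one. By (ii), (F1) and (F3), the lattice $e_\tau D'$ has rank one and $e_\tau D=p\,e_\tau D'$.

The nonvanishing statements in Step 2 give $\tilde u\,e_\sigma D=e_\tau D$ and $\tilde v\,e_\tau D'=e_\sigma D'$. Hence
$$pw\,e_\sigma D=\tilde v\,e_\tau D=p\,\tilde v\,e_\tau D'=p\,e_\sigma D.$$
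By Nakayama's lemma, $w$ is not in the radical of the local ring $e_\sigma Se_\sigma$. So $w$ is a unit.

It follows that $\tilde v\tilde u=pw$ is injective on $e_\sigma\Delta_{\mathcal O}(\mu)$. Thus $\tilde u$ embeds $e_\sigma\Delta_{\mathcal O}(\mu)$ in $e_\tau\Delta_{\mathcal O}(\mu)$. Comparing ranks proves the theorem. ∎

## 4. The counterexample in type $F_4$

From now on $p=3$.

### 4.1. Some Weyl modules for $\mathrm{Sp}_6$

For $\mathrm{Sp}_6$ we use the usual coordinates, so $\rho=(3,2,1)$. We write a $\rho$-shifted weight $(z_1,z_2,z_3)$ as a string of digits. Thus $L_{321}$ is the trivial module and $L_{421}$ is the natural module.

The terms of (F1) come from the following substitutions, where $i<j$ and $m=3,6,9,\dots$:
$$\begin{aligned}z_i&\mapsto2m-z_i&&(m<z_i),\\(z_i,z_j)&\mapsto(z_j+m,\ z_i-m)&&(m<z_i-z_j),\\(z_i,z_j)&\mapsto(m-z_j,\ m-z_i)&&(m<z_i+z_j).\end{aligned}$$
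For example, the nonzero terms for $751$ are $(7,4,2)$, $(2,5,-4)$ and $(-2,-4,1)$, each with $m=3$, and $(4,2,1)$ with $m=9$. In this way one finds
$$J_{431}=\chi_{321},\quad J_{421}=J_{542}=0,\quad J_{742}=J_{821}=\chi_{542},\quad J_{751}=\chi_{742}-\chi_{542}+\chi_{421}.$$
Put $d(z)=\big([\Delta_z:L_{421}],\,[\Delta_z:L_{751}]\big)$. These formulas give
$$d(421)=(1,0),\qquad d(542)=d(742)=d(821)=(0,0),\qquad d(751)=(1,1),\tag{3}$$
$$[\Delta_{431}:L_{321}]=1,\qquad[J_{751}:L_{421}]=1.\tag{4}$$

### 4.2. The weights

Realize $F_4$ in coordinates $(z_0,z_1,z_2,z_3)$. The long roots are $\pm2\varepsilon_i$ and $(\pm1,\pm1,\pm1,\pm1)$, and the short roots are $\pm\varepsilon_i\pm\varepsilon_j$. The simple roots and fundamental weights are
$$\alpha_1=(1,-1,-1,-1),\quad\alpha_2=2\varepsilon_3,\quad\alpha_3=\varepsilon_2-\varepsilon_3,\quad\alpha_4=\varepsilon_1-\varepsilon_2,$$
$$\omega_1=(2,0,0,0),\quad\omega_2=(3,1,1,1),\quad\omega_3=(2,1,1,0),\quad\omega_4=(1,1,0,0).$$
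So $\rho=(8,3,2,1)$. The last three coordinates are those of §4.1 for the Levi subgroup of type $C_3$. Take
$$\lambda=\omega_1+\omega_4,\qquad\sigma=\omega_3,\qquad\tau=\omega_1,\qquad\mu=2\omega_2+2\omega_3.$$
Then
$$f+\rho=(17,7,5,1),\qquad a+\rho=(17,4,2,1),\qquad x:=\mu+\rho=(18,7,6,3).$$

Hypotheses (i) and (ii) follow from (4) and (F2).

For (iii), note that $\mu-f=\alpha_1+3\alpha_2+3\alpha_3+\alpha_4$. If $\sigma'>\sigma$ and $\lambda+3\sigma'\le\mu$, then $\sigma'-\sigma$ is $\alpha_2$, $\alpha_3$ or $\alpha_2+\alpha_3$. The resulting weights are $(2,1,1,2)$, $(2,1,2,-1)$ and $(2,1,2,1)$, and none is dominant.

### 4.3. The decomposition numbers

**Proposition 1.** *We have $[\Delta(\mu):L(f)]=1$ and $[\Delta(\mu):L(a)]=0$.*

*Proof.* Consider a term $\chi_y$ of $J_x$, where $y=x-t\beta$ and $t=\langle x,\beta^\vee\rangle-m$. Since $2\varepsilon_0$ is the highest root, the zeroth coordinate of the dominant conjugate of $y$ is the maximum of $\langle y,\gamma^\vee\rangle$ over long roots $\gamma$. So $\chi_y$ can involve $L(a)$ or $L(f)$ only if $\langle y,\gamma^\vee\rangle\ge17$ for some long root $\gamma$.

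The point $y$ lies strictly between $x$ and $s_\beta x$. Thus $\langle y,\gamma^\vee\rangle$ is a proper convex combination of $\langle x,\gamma^\vee\rangle$ and $\langle x,(s_\beta\gamma)^\vee\rangle$. On long roots, $\langle x,\gamma^\vee\rangle$ equals $18$ at $\gamma_0=2\varepsilon_0$, equals $17$ at $\gamma_1=(1,1,1,1)$, and is at most $14$ elsewhere.

Hence we need $\gamma=\gamma_0$, or $s_\beta\gamma=\gamma_0$, or $\gamma=s_\beta\gamma=\gamma_1$. Let $\beta_0\geq 0$ be the zeroth coordinate of $\beta$. In the first two cases, $\langle y,\gamma^\vee\rangle$ is $18-t\beta_0$ and $18-m\beta_0$ respectively. As $m\ge3$, only three kinds of term matter:

- those with $\beta_0=0$;
- those with $\beta\perp\gamma_1$;
- those with $\beta_0=t=1$.

The terms with $\beta_0=0$ come from the substitutions of §4.1 applied to $763$. The nonzero ones are $(-1,6,3)$, $(3,6,-1)$, $(5,6,3)$ and $(6,5,3)$. Each has $v_3(m)=1$, and they cancel in pairs. This also shows that $J_{763}=0$ for $\mathrm{Sp}_6$.

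The table lists all remaining terms, with $\langle z\rangle$ standing for $\chi_{(17,z)}$. To evaluate a term, sort its coordinates, apply $s_{\alpha_1}$ if needed, and change the sign of the last coordinate if needed. For example,
$$\chi_{(10,15,6,3)}=-\chi_{(15,10,6,3)}=\chi_{(17,8,4,1)}.$$

| $\beta$ | $m$ | $y$ | $v_3(m)\chi_y$ |
|---|---|---|---|
| $\varepsilon_0-\varepsilon_1$ | 3 | $(10,15,6,3)$ | $\langle841\rangle$ |
| | 6 | $(13,12,6,3)$ | $\langle821\rangle$ |
| | 9 | $(16,9,6,3)$ | $-2\langle852\rangle$ |
| $\varepsilon_0-\varepsilon_2$ | 3 | $(9,7,15,3)$ | $-\langle751\rangle$ |
| | 6 | $(12,7,12,3)$ | $0$ |
| | 9 | $(15,7,9,3)$ | $2\langle751\rangle$ |
| $\varepsilon_0-\varepsilon_3$ | 3 | $(6,7,6,15)$ | $0$ |
| | 6 | $(9,7,6,12)$ | $\langle421\rangle$ |
| | 9 | $(12,7,6,9)$ | $-2\langle421\rangle$ |
| | 12 | $(15,7,6,6)$ | $0$ |
| $(1,1,-1,-1)$ | 3 | $(13,2,11,8)$ | $\langle742\rangle$ |
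| | 6 | $(16,5,8,5)$ | $0$ |
| $(1,-1,1,-1)$ | 3 | $(14,11,2,7)$ | $-\langle841\rangle$ |
| | 6 | $(17,8,5,4)$ | $0$ |
| $(1,-1,-1,1)$ | 3 | $(17,8,7,2)$ | $0$ |
| $(1,-1,1,1)$ | 9 | $(17,8,5,2)$ | $2\langle852\rangle$ |
| $\varepsilon_0+\varepsilon_1$ | 24 | $(17,6,6,3)$ | $0$ |

The terms $(17,8,5,4)$ and $(17,8,7,2)$ vanish because they are orthogonal to $\alpha_1$. The total is
$$\langle821\rangle+\langle742\rangle+\langle751\rangle-\langle421\rangle.$$
By (F2) and (3), the multiplicities of $L(a)$ and $L(f)$ in $J(\mu)$ are given by $(1,1)-(1,0)=(0,1)$. Now apply (F1). ∎

Proposition 1 and Theorem B prove Theorem A(1).

## 5. The counterexamples in type $C$

### 5.1. More decomposition numbers for $\mathrm{Sp}_6$

Let $V$ be the natural module. We use three standard facts.

- Brauer's formula: $\chi_z\cdot\operatorname{ch}E=\sum_\gamma(\dim E_\gamma)\chi_{z+\gamma}$.
- By the linkage principle, the number of coordinates of $z$ divisible by 3 is constant on each block.
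- If $E$ has highest weight $\gamma$, then $L_{z+\gamma}$ occurs in $E\otimes L_z$. So for every module $M$,
$$[M:L_z]\le[E\otimes M:L_{z+\gamma}].\tag{5}$$

The substitutions of §4.1 give $J_{653}=J_{763}=J_{863}=0$ and
$$\begin{aligned}
J_{651}&=\chi_{642}-\chi_{543}-\chi_{532}+2\chi_{431}-\chi_{321},\\
J_{841}&=\chi_{751}+\chi_{742}+\chi_{421},\\
J_{852}&=\chi_{841}+2\chi_{751}+\chi_{742}-2\chi_{421},\\
J_{854}&=\chi_{852}-\chi_{841}+\chi_{421},\\
J_{872}&=\chi_{854}+\chi_{852}+\chi_{821}-\chi_{751},\\
J_{874}&=\chi_{872}+\chi_{854}+2\chi_{852}-\chi_{821}-\chi_{751}-\chi_{742}+\chi_{421}.
\end{aligned}$$
Omitting the terms $\chi_z$ with $z\not\ge651$, they also give
$$\begin{aligned}
J_{831}&\equiv\chi_{651},\\
J_{853}&\equiv\chi_{743}+2\chi_{651},\\
J_{862}&\equiv\chi_{853}+\chi_{831}+2\chi_{761}-\chi_{651},\\
J_{864}&\equiv\chi_{862}+2\chi_{853}-\chi_{831}+\chi_{765}-\chi_{651},\\
J_{873}&\equiv\chi_{864}+2\chi_{862}+\chi_{853}-\chi_{765}-2\chi_{761}-\chi_{743}.
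\end{aligned}$$

**Lemma 2.**

- **(a)** *We have $d(852)=(1,1)$ and $d(854)=d(872)=(0,0)$. Also $[J_{874}:L_{421}]=2$ and $[J_{874}:L_{751}]=1$.*
- **(b)** *We have $[J_{651}:L_{321}]=1$.*
- **(c)** *$L_{651}$ occurs in each of $\Delta_{853}$, $\Delta_{862}$, $\Delta_{864}$ and $\Delta_{873}$.*

*Proof.* (a) The only Weyl factor of $V\otimes\Delta_{854}$ with no coordinate divisible by 3 is $\Delta_{754}$. By (5),
$$[\Delta_{854}:L_{751}]\le[\Delta_{754}:L_{851}]=0,$$
$$[\Delta_{854}:L_{421}]\le[\Delta_{754}:L_{521}]\le[\Lambda^2V\otimes\Delta_{754}:L_{631}].$$
The Weyl factors of $\Lambda^2V\otimes\Delta_{754}$ with two coordinates divisible by 3 are $\Delta_{653}$ and $\Delta_{763}$. Both are simple, so $d(854)=(0,0)$.

The formula for $J_{841}$ and (3) give $d(841)=(t,1)$ with $t\in\{1,2\}$. Then $[J_{852}:L_{421}]=t>0$, so $L_{421}$ occurs in $\Delta_{852}$. Since $d(854)=(0,0)$, the formula for $J_{854}$ forces $d(852)=(t-1,1)$. Hence $t=2$ and $d(852)=(1,1)$. The remaining assertions follow by substituting into $J_{872}$ and $J_{874}$.

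(b) For $z=642,543,532$, the Weyl factors of $V\otimes\Delta_z$ with no coordinate divisible by 3 are among $\Delta_{742}$ and $\Delta_{542}$. By (5) and (3), $[\Delta_z:L_{321}]=0$. By (4), we get $[J_{651}:L_{321}]=2-1=1$.

(c) Put $b(z)=[\Delta_z:L_{651}]$. Applying (5) with $E=V$ gives $b(743)=b(765)=0$ and $b(761)\le1$. The first two congruences give $b(831)=1$ and $b(853)\ge1$. The multiplicities of $L_{651}$ in $J_{862}$, $J_{864}$ and $J_{873}$ are then, successively, at least $1$, $1$ and $2$. ∎

### 5.2. A Casimir operator

Let $\Omega$ be the Casimir element, normalized to act on the Weyl module with shifted highest weight $z$ by $\sum z_i^2$. It lies in $\mathcal U_{\mathcal O}$ because 2 is invertible.

Put $Y=\Delta_{863}$, which is simple. The module $M=V\otimes Y$ has Weyl factors
$$963,\ 763,\ 853,\ 862,\ 864,\ 873.\tag{6}$$
Let $\xi$ be the endomorphism $\Omega-110$ of $M$.

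**Proposition 3.** *We have $[\ker\xi^2:L_{321}]\le3$ and $[\ker\xi^2:L_{651}]\ge4$.*

We first record an observation, valid also for $\mathrm{GL}_2$. Let $X$ be a lattice whose reduction is a tilting module with highest weight $\nu$ of multiplicity one. Let $\pi$ be the equivariant projection of $X\otimes K$ onto $V_K(\nu)$. Then
$$X\cap V_K(\nu)=\Delta_{\mathcal O}(\nu),\qquad\pi X=\nabla_{\mathcal O}(\nu).\tag{7}$$
Indeed, the highest weight space generates a copy of $\Delta_{\mathcal O}(\nu)$. Its inclusion in $X$ remains injective modulo 3, since a Weyl filtration of $X/3X$ can be chosen to start with $\Delta(\nu)$. This proves the first equality. The second follows by contravariant duality.

*Proof of Proposition 3.* Put $R=V_{\mathcal O}\otimes V_{\mathcal O}\otimes Y_{\mathcal O}$, using the Weyl lattices. Its reduction is a tensor product of tilting modules, so it is tilting [J2, II.4.21]. Define three endomorphisms of $R$:

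- $\xi=\Omega-110$, acting on the last two factors;
- $c=\Omega-111$, acting on all of $R$;
- $s$, the interchange of the first two factors.

The operator $c$ commutes with $\xi$ and $s$. For $z\in\{421,751\}$, let $e_z$ be an idempotent belonging to $L_z$, as in (F3).

**Claim.** *Both lattices $e_zR$ have rank 4. Modulo 3, the operator $c$ is zero on $e_{751}R$ and nonzero on $e_{421}R$.*

We have $R=(S^2V_{\mathcal O}\otimes Y_{\mathcal O})\oplus(\Lambda^2V_{\mathcal O}\otimes Y_{\mathcal O})$. Block decompositions lift to $\mathcal O$. In either summand, let $X$ be the part lying in blocks with no coordinate divisible by 3. Its Weyl factors are $852,854,872,874$, once each.

Let $D\subseteq D'$ be the minimal and maximal lattices for $874$. By Lemma 2(a) and (7), $e_zX/e_zD$ is free of rank one. It maps onto $e_zD'/e_zD$, which is therefore cyclic. Also $e_zD\subseteq3e_zD'$, because the image of $D$ in $D'/3D'$ is $L_{874}$. So $e_zD'$ has rank at most one. Lemma 2(a) now shows that the rank is exactly one, and that
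$$e_{421}D=9\,e_{421}D',\qquad e_{751}D=3\,e_{751}D'.$$

Thus $e_zX$ has rank 2. By (7), $3\pi$ preserves $e_{751}X$ but does not preserve $e_{421}X$. The eigenvalues of $c$ on $852$ and $874$ are $-18$ and $18$. Hence $c=-18+36\pi$ on $e_zX$, and the claim follows.

Next we derive two identities on $e_zR$. In $R\otimes K$, the constituent $852$ arises from the factors $853$ and $862$ of (6), on which $\xi$ is $-12$ and $-6$. The constituent $874$ arises from $864$ and $873$, on which $\xi$ is $6$ and $12$. Checking these four pairs of eigenvalues gives
$$\xi^2=c\,\xi-72,\qquad c^2=324.\tag{8}$$

Let superscripts indicate the tensor factors on which $\Omega$ acts. The coproduct formula for the usual Casimir element $\Omega-14$ gives
$$\Omega^{123}-14=\Omega^{12}+\Omega^{13}+\Omega^{23}-\Omega^1-\Omega^2-\Omega^3.$$
Here $\Omega^1=\Omega^2=21$ and $\Omega^3=109$. On the two nontrivial constituents of $V_K\otimes V_K$ we have $\Omega^{12}=28+2s$. The trivial constituent does not contribute to $e_zR$. Therefore
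$$c=\xi+s\xi s+2s\quad\text{on }e_zR.\tag{9}$$

Now reduce modulo 3. By (8) and the claim, $\xi^2$ vanishes on $e_{751}(R/3R)$. Suppose it also vanished on $e_{421}(R/3R)$. Then $c\xi=0$ there, and so $c\,s\xi s=0$. Multiplying (9) by $c$ would give $2cs=c^2=0$, contrary to the claim. Hence the kernel of $\xi^2$ on this four-dimensional space has dimension at most 3.

Finally, $R/3R=V\otimes M$. Apply (5) to the kernel and the image of $\xi^2$ on $M$. This gives
$$[\ker\xi^2:L_{321}]\le3,\qquad[\operatorname{im}\xi^2:L_{651}]=0.$$
By (6) and Lemma 2(c), $[M:L_{651}]\ge4$. The proposition follows. ∎

### 5.3. The group $\mathrm{Sp}_{10}$

Let $G=\mathrm{Sp}_{10}$, so $\rho=(5,4,3,2,1)$. Take
$$\lambda=\omega_1,\qquad\sigma=\omega_2+\omega_4,\qquad\tau=2\omega_2,\qquad\mu+\rho=(13,10,8,6,3).$$
Then $f+\rho=(12,10,6,5,1)$ and $a+\rho=(12,10,3,2,1)$.

**Lemma 4.** *For every shifted dominant weight $z$ of $\mathrm{Sp}_6$ with $z_1\le9$,*
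$$[\Delta(\mu):L_{(12,10,z)}]=[\ker\xi^2:L_z].$$

*Proof.* Let $H=\mathrm{GL}_2\times\mathrm{Sp}_6$ be the Levi subgroup obtained by omitting $\alpha_2$. Call the coefficient of $\alpha_2$ in $\mu-\nu$ the *level* of a weight $\nu$. Let $N_i$ be the level $i$ part of $\Delta(\mu)$. Then $N_0=\Delta_{(13,10)}\boxtimes Y$ is a simple $H$-module.

Let $\Psi$ be the set of positive roots with $\alpha_2$-coefficient one. Choose root vectors $E_\beta,F_\beta$ that are dual under the invariant form. The span $\mathfrak n$ of the $F_\beta$ with $\beta\in\Psi$ is the $H$-module $W^*\boxtimes V$, where $W$ is the natural module of $\mathrm{GL}_2$.

The action map $\mathfrak n\otimes N_0\to N_1$ is surjective by the PBW theorem. Since $\langle\mu+\rho,\alpha_2^\vee\rangle=2$, Weyl's formula shows that $\Delta(\mu)$ and the parabolic Verma module have the same character in levels 0 and 1. So the action map is an isomorphism, and
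$$N_1\cong(W^*\otimes\Delta_{(13,10)})\boxtimes M.$$

As $N_0$ is simple, the radical of $\Delta(\mu)$ is zero in level 0. In level 1 it is the common kernel of the $E_\beta$ with $\beta\in\Psi$. By the isomorphism above, this is the kernel of $2\sum_{\beta\in\Psi}F_\beta E_\beta$ on $N_1$.

That operator is the difference of the Casimir elements of $G$ and $H$, both normalized to act on highest weight $\nu$ by $|\nu+\rho|^2$. Since $|\mu+\rho|^2=378$, it equals
$$378-\Omega_{\mathrm{GL}_2}-\Omega_{\mathrm{Sp}_6}\equiv-(\eta+\xi)\pmod3,\qquad\text{where }\eta=\Omega_{\mathrm{GL}_2}-244.$$
By (F2), the multiplicity we want is therefore $[\ker(\eta+\xi):L_{(12,10)}\boxtimes L_z]$.

The tilting module $W^*\otimes\Delta_{(13,10)}$ has Weyl factors $(13,9)$ and $(12,10)$. The second is simple, and $J_{(13,9)}=\chi_{(12,10)}$. Over $\mathcal O$, an idempotent belonging to $L_{(12,10)}$ therefore cuts out a lattice of rank 2. On this lattice $\eta=6\pi$, and by (7) the lattice is not preserved by $\pi$. Its reduction modulo 3 is thus $k[\eta]/(\eta^2)$.

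Let $e$ be an idempotent belonging to $L_z$. An element $1\otimes m_0+\eta\otimes m_1$ of $k[\eta]/(\eta^2)\otimes eM$ is killed by $\eta+\xi$ exactly when $m_0=-\xi m_1$ and $\xi^2m_1=0$. This proves the lemma. ∎

We now check the hypotheses of Theorem B. By (F2), hypothesis (i) follows from (4), and (ii) follows from Lemma 2(b).

For (iii), we have
$$\mu-f=\alpha_1+\alpha_2+3\alpha_3+4\alpha_4+3\alpha_5.$$
If $\sigma'>\sigma$ and $\lambda+3\sigma'\le\mu$, then $\sigma'-\sigma$ is a sum of distinct roots among $\alpha_3,\alpha_4,\alpha_5$. Since $\sigma=(2,2,1,1,0)$, the only dominant possibilities for $\sigma'$ are $(2,2,2,0,0)$ and $(2,2,2,1,1)$. These correspond to $z=921$ and $z=954$ in Lemma 4.

Neither $L_{921}$ nor $L_{954}$ occurs in $M$. Indeed, in (6) the factor $\Delta_{963}$ is the simple Steinberg module, and every other factor has first coordinate at most 8. So (iii) holds.

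By Lemma 4 and Proposition 3,
$$[\Delta(\mu):L(a)]\le3<4\le[\Delta(\mu):L(f)].$$
By Theorem B, $Q_1(\omega_1)$ does not lift to $\mathrm{Sp}_{10}$.

## 6. Higher rank and higher Frobenius kernels

Let $G=\mathrm{Sp}_{2n}$ with $n>5$. Take
$$\lambda=\omega_{n-4},\qquad\sigma=\omega_{n-5}+\omega_{n-3}+\omega_{n-1},\qquad\tau=\omega_{n-5}+2\omega_{n-3},$$
$$\mu=\lambda+3\sigma+\alpha_{n-4}+\alpha_{n-3}+3\alpha_{n-2}+4\alpha_{n-1}+3\alpha_n.$$
These weights are dominant. On the Levi subgroup of type $C_5$ they restrict to the weights of §5.3. The differences $\sigma-\tau$ and $\mu-f$ lie in the root lattice of that subgroup, and so does $\mu-\nu$ whenever $f\le\nu\le\mu$. By (F2), hypotheses (i)–(iii) and the two decomposition numbers are unchanged. This proves Theorem A(2).

Finally, let $r\ge2$, put $q=p^{r-1}$, and let $\mathrm{St}=L((q-1)\rho)$. Suppose that $Q$ is a lift of $Q_r((q-1)\rho+q\lambda)$. Set
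$$Q'=\operatorname{Hom}_{G_{r-1}}(\mathrm{St},Q)^{(1-r)},$$
which is a $G$-module. For every $G_1$-module $N$,
$$\operatorname{Hom}_{G_1}(N,Q')\cong\operatorname{Hom}_{G_r}(\mathrm{St}\otimes N^{(r-1)},Q).$$
The right side is exact in $N$. It is one-dimensional for $N=L(\lambda)$ and zero for every other simple module. So $Q'$ is a lift of $Q_1(\lambda)$. Theorem A(3) therefore follows from parts (1) and (2). ∎

**Remark.** Our examples all have $p=3$. They do not decide the conjecture in type $A$, or in the open cases in other characteristics. Theorem B applies to those cases too.

## References

[B] J. W. Ballard, *Injective modules for restricted enveloping algebras*, Math. Z. 163 (1978), 57–63.

[BNPS1] C. P. Bendel, D. K. Nakano, C. Pillen, P. Sobaje, *Counterexamples to the tilting and $(p,r)$-filtration conjectures*, J. Reine Angew. Math. 767 (2020), 193–202.

[BNPS2] C. P. Bendel, D. K. Nakano, C. Pillen, P. Sobaje, *On Donkin's tilting module conjecture II: counterexamples*, Compositio Math. 160 (2024); arXiv:2107.11615.

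[BNPS3] C. P. Bendel, D. K. Nakano, C. Pillen, P. Sobaje, *On Donkin's tilting module conjecture III: new generic lower bounds*, arXiv:2209.04675.

[BNPS4] C. P. Bendel, D. K. Nakano, C. Pillen, P. Sobaje, *On Donkin's tilting module conjecture IV: new frontiers*, arXiv:2609.13483.

[DG] S. Donkin, H. Geranios, *On the Humphreys–Verma conjecture for semisimple algebraic groups of rank 2*, arXiv:2606.23954.

[GK] M. Gros, M. Kaneda, *Contraction par Frobenius de $G$-modules*, Ann. Inst. Fourier 61 (2011), 2507–2542.

[HV] J. E. Humphreys, D.-N. Verma, *Projective modules for finite Chevalley groups*, Bull. Amer. Math. Soc. 79 (1973), 467–468.

[J1] J. C. Jantzen, *Darstellungen halbeinfacher Gruppen und ihrer Frobenius-Kerne*, J. Reine Angew. Math. 317 (1980), 157–199.

[J2] J. C. Jantzen, *Representations of Algebraic Groups*, 2nd ed., Amer. Math. Soc., 2003.

[KN] T. Kildetoft, D. K. Nakano, *On good $(p,r)$-filtrations for rational $G$-modules*, J. Algebra 423 (2015), 702–725.

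[Y] Y. Yoshii, *Primitive idempotents of the hyperalgebra for the $r$-th Frobenius kernel of $\mathrm{SL}(2,k)$*, arXiv:2410.16894.
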